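\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\JJ}{\mathbb J}
\newcommand{\dd}{\mathsf d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Localized states for the disordered FPUT chain]
{Anderson localized states for the disordered Fermi--Pasta--Ulam--Tsingou chain}
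\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, almost surely, every finite set of normal modes of the infinite
Fermi--Pasta--Ulam--Tsingou chain with random masses continues to a large family
of spatially localized quasi-periodic solutions. This carries nonlinear Anderson
localization over to a momentum conserving lattice, whose localization length
is unbounded.

\medskip
\noindent\textbf{MSC[2020]:} 37K55, 37K60, 82B44

\noindent\textbf{Key words:} Anderson localization, FPUT chain, random masses, KAM theory
\end{abstract}

\maketitle

\section{Introduction and Main Result}

Consider the Fermi--Pasta--Ulam--Tsingou (FPUT) chain with random masses:
\begin{equation}\label{FPU}
m_x\ddot q_x=W'(q_{x+1}-q_x)-W'(q_x-q_{x-1}),\qquad x\in\Z.
\end{equation}
The $m_x$ are independent and identically distributed, with a bounded density
supported in $[m_-,m_+]\subset(0,\infty)$. The interaction is real analytic near $0$, and
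\[
W(r)=\tfrac12r^2+V(r),\qquad V(r)=O(r^3).
\]
This includes the $\alpha$, $\beta$ and Toda chains, at any strength of the disorder.
Write $(\dd q)_x=q_{x+1}-q_x$ and $-\Delta=\dd^*\dd$. We regard \eqref{FPU} as an
evolution equation for $u=(\dd q,\dot q)$ in the energy space
$Y=\ell^2(\Z)\times\ell^2(\Z)$.

For $V=0$ this is Dyson's disordered chain \cite{Dys53}. Its {\it normal modes}
are the real solutions of
\[
-\Delta\phi=\mu^2m\phi,\qquad \sum_xm_x\phi(x)^2=1,\qquad \mu>0.
\]
Each frequency $\mu$ determines its mode up to sign. Almost surely the modes
form a basis and decay exponentially. However, their frequencies are dense in an
interval with endpoint $0$, and the localization length diverges like $\mu^{-2}$
as $\mu\to0$ \cite{MI70}. The divergence comes from the symmetry
$q\mapsto q+{\rm const}$, that is, from conservation of momentum.

Modes $\phi_1,\dots,\phi_b$ with distinct frequencies
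$\omega^{(0)}=(\mu_1,\dots,\mu_b)$ give the linear motions
$q=\sum_la_l\cos(\theta_l+\mu_lt)\phi_l$. In $Y$ these read
$u^{(0)}(\theta+\omega^{(0)}t,a)$, where
\[
u^{(0)}(\theta,a)=\sum_{l=1}^ba_l\big(\cos\theta_l\,\dd\phi_l,\
-\mu_l\sin\theta_l\,\phi_l\big),\qquad \theta\in\T^b .
\]
We ask whether they survive when $V\neq0$. If $b\ge2$, the nonlinearity generates
frequencies $k\cdot\omega$, $k\in\Z^b$, arbitrarily close to $0$. It therefore
drives sound waves that travel arbitrarily far. The following theorem shows that
localized motions persist nonetheless.

\begin{thm}\label{mthm}
For every $b\ge1$ there is $c>0$ such that the following holds for almost every
sequence of masses. Take any $b$ normal modes with distinct frequencies, and any
$A>1$. There are $\eps_*,C>0$ such that for $0<\eps<\eps_*$ there is a compact set
$\mathcal C\subset[1,A]^b$ with
\[
\meas([1,A]^b\setminus\mathcal C)\le\sqrt\eps ,
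\]
and for each $a\in\mathcal C$ there are a Diophantine vector $\omega=\omega(a)$
and a real analytic map $u(\cdot,a):\T^b\to Y$ with these properties.
\begin{itemize}
\item[(1)] For every $\theta$, $u(\theta+\omega t,a)$ solves \eqref{FPU}, and
$|\omega-\omega^{(0)}|\le C\eps$.
\item[(2)] On $\T^b\times\mathcal C$, the supremum norm and the Lipschitz constant
of $u-\eps u^{(0)}$ are at most $\eps^{3/2}$.
\item[(3)] $|u_x(\theta,a)|\le C\eps e^{-|x|^c}$ for all $x\in\Z$ and $\theta\in\T^b$.
\item[(4)] The flow linearized along these solutions has norm at most $C(1+t^2)$
on $Y$. In particular all Lyapunov exponents vanish.
\end{itemize}
\end{thm}

\begin{rem}
By (2) the tori are embedded. Different $a$ give different tori, since the largest
Fourier coefficients of the $b$ functions $\sum_xm_x\phi_l(x)\dot q_x(t)$ determine $a$.
Moreover, multiples of the vectors $u^{(0)}(\theta,a)$ are dense in $Y$ as the modes
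and $A$ vary. So the union $\mathcal T$ of all the tori satisfies, almost surely,
\[
\dist(\eps u_*,\mathcal T)=o(\eps)\quad\text{as }\eps\to0,\qquad\text{for every }u_*\in Y.
\]
The theorem makes no claim about initial data outside $\mathcal T$.
\end{rem}

\subsection{Pinned lattices and the nonlinear Schr\"odinger equation}
The construction of localized states in disordered nonlinear lattices goes back to
Fr\"ohlich, Spencer and Wayne \cite{FSW86}, whose oscillators have no linear coupling,
and to Albanese and Fr\"ohlich \cite{AF88}, who found periodic solutions. Bourgain and
Wang \cite{BW08} obtained quasi-periodic solutions of the nonlinear random Schr\"odinger
equation at large disorder. The result closest to ours is that of Liu and Wang
\cite{LW24}. They treat the same equation on $\Z$ at any disorder, with probability
close to one, for modes whose centers lie in well separated boxes. For quasi-periodic
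potentials see \cite{GYZ14,SW23}. For almost sure KAM results with a white noise
potential and discrete spectrum, see \cite{DJY26}.

All these lattice models have an on-site potential and a uniformly bounded localization
length. Without pinning, even the harmonic chain shows power-law energy tails and
growing moments. We refer to \cite{LSA10} for this and for simulations of the anharmonic
chain. {\it To our knowledge, no localized solution with two or more independent
frequencies was previously known for \eqref{FPU} with $V\ne0$.}
Theorem~\ref{mthm} also allows the modes to overlap, and it needs no twist condition.

\subsection{Ideas of the proof and new ingredients}
We run a KAM iteration in the style of Kuksin and P\"oschel \cite{Kuk93,Pos96}.
Three points require new arguments.

\smallskip
\noindent{\bf (i) Harmonics of overlapping modes.}
The gradient of $\sum_ik_i\mu_i$ with respect to the masses is a linear combination
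of the squares $\phi_i^2$. We show that any $\beta$ such squares are quantitatively
independent on a window whose length depends only on $\beta$. The proof combines a
Vandermonde determinant with a dimension count. It gives polynomial lower bounds on the
harmonics, and it lets a fixed finite set of masses serve as parameters throughout.

Vandermonde determinants were used to bound harmonics by Bambusi \cite{Bam03} and, for
dense frequencies, by Shi and Wang \cite{SW23}. There they come from derivatives in the
Klein--Gordon mass. The link between squares of eigenfunctions and non-resonance appears
in \cite{PS10}, and in \cite{Klo11} for two random eigenvalues. Other bounds on random
harmonics are in \cite{LW24,DHP23}.

\smallskip
\noindent{\bf (ii) Frequencies accumulating at zero.}
A bounded region couples to infinitely many low frequency modes, with a strength that
decays only polynomially. We keep all of these modes at every step. Their frequencies
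have a polynomial counting function, which suffices for the measure estimates.
(Yuan \cite{Yua21} treated explicit normal frequencies with a finite limit point.)
The divisors with $k=0$ never occur. Static forces are removed by translations of $Y$,
and static quadratic terms stay in a positive definite normal form.

\smallskip
\noindent{\bf (iii) Spatial decay.}
Our changes of variables involve arbitrarily extended modes, so we estimate them only
in $Y$. We switch on the nonlinearity one spatial shell at a time. After each step, the
decay of the approximate torus is recovered from its invariance equation.

\subsection{Structure of the paper}
Sect.~2 sets up the Hamiltonian and states a version of Theorem~\ref{mthm} with
parameters. Sect.~3 contains the estimates on the harmonic chain. Sect.~4 carries out
the iteration and then removes the parameters.

\section{The general scheme}

Fix masses $m$ whose modes $\phi_j$, $j\in\N$, form a basis. Number them so that the
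chosen modes have indices in $S=\{1,\dots,b\}$. The scalar product
$\langle\cdot,\cdot\rangle$ of $Y$ is extended bilinearly to complex vectors, and we use
the same letter for a space and its complexification. We write $|k|$ for the supremum
norm, and $\chi_L$ for multiplication by the indicator of $[-L,L]$.

Define
\[
J=\begin{pmatrix}0&\dd\, m^{-1/2}\\-m^{-1/2}\dd^*&0\end{pmatrix},\qquad
{\bf e}_j=(\mu_j^{-1}\dd\phi_j,0),\qquad {\bf f}_j=(0,\sqrt m\,\phi_j).
\]
The operator $J$ is bounded, skew-adjoint and injective, and it couples only neighboring
sites. The ${\bf e}_j,{\bf f}_j$ form an orthonormal basis of $Y$, with
$J{\bf e}_j=-\mu_j{\bf f}_j$ and $J{\bf f}_j=\mu_j{\bf e}_j$. Let $\pi_j$ be the
orthogonal projection onto their span.

Put $\ell(\beta)=\beta(3\beta+1)+1$ and $\Lambda=\{1,\dots,\ell(b+2)\}$.
For $\xi\in[-1,1]^\Lambda$, extended by zero to $\Z$, define new masses by
\[
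1/m^\xi_x=1/m_x+\eps\xi_x .
\]
For the chain with masses $m^\xi$ we use the variables $y=(r,v)$ given by
\begin{equation}\label{var}
\dd q=\eps r,\qquad m^\xi\dot q=\eps\sqrt m\,v .
\end{equation}
Then \eqref{FPU} becomes $\dot y=J\nabla H(y)$, where
\begin{equation}\label{ham}
H(y)=\tfrac12\langle y,y\rangle+\tfrac\eps2\langle T_\xi y,y\rangle
+\eps^{-2}\sum_xV(\eps r_x),\qquad T_\xi(r,v)=(0,\xi mv).
\end{equation}

\subsection{Action-angle variables}
Let $Z$ be the closed span of the ${\bf e}_j,{\bf f}_j$ with $j\notin S$. Set
\begin{equation}\label{Phi0}
\Phi_0(\theta,I,z)=\sum_{l=1}^b\mu_la_l\Big(1+\frac{2I_l}{\mu_la_l^2}\Big)^{1/2}
(\cos\theta_l\,{\bf e}_l-\sin\theta_l\,{\bf f}_l)+z,\qquad z\in Z.
\end{equation}
In these coordinates
$\frac12\langle y,y\rangle={\rm const}+\omega^{(0)}\cdot I+\frac12\langle z,z\rangle$,
and the vector field of a Hamiltonian $F$ is
\[
\JJ\nabla F:=(\partial_IF,\,-\partial_\theta F,\,J\nabla_zF).
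\]
We call a map $\Phi$ from these coordinates to $Y$ {\it Poisson} if
$D\Phi\,\JJ\,D\Phi^{\top}=J$. The map $\Phi_0$ is Poisson.

The parameters are $\zeta=(\xi,a)\in\cO_{-1}:=[-1,1]^\Lambda\times[1,2A]^b$.
Most of the paper is devoted to the following statement. In it, $u^{(0)}$ and
$\omega^{(0)}$ are built from the modes of $m$.

\begin{thm}\label{pthm}
For almost every $m$, any $b$ modes and any $A>1$, there is $M\ge1$ with the following
property. For $0<\eps<1/M$ there is a compact $\cO\subset\cO_{-1}$ with
$\meas(\cO_{-1}\setminus\cO)\le\eps$. For $(\xi,a)\in\cO$, the chain with masses
$m^\xi$ has an analytic torus $u$ with Diophantine frequency satisfying {\rm(1), (3), (4)}
of Theorem~\ref{mthm} with $C=M$. For each $\xi$, the supremum norm and the Lipschitz
constant in $(\theta,a)$ of $u-\eps u^{(0)}$ are at most $\eps^{7/4}$.
\end{thm}

\section{Linear analysis}

The constants $C,c$ in this section are deterministic. Put $E_+=4/m_-$.
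We study solutions of
\begin{equation}\label{rec}
\phi(x+1)+\phi(x-1)=(2-Em_x)\phi(x),\qquad 0\le E\le E_+ .
\end{equation}
Let $\vec\phi(x)=(\phi(x),\phi(x-1))$, and let $T_{x',x}(E)\in SL_2(\R)$ be the matrix
taking $\vec\phi(x)$ to $\vec\phi(x')$. On $\R^2$ we use the Euclidean norm.

\subsection{Localization down to zero frequency}
We need a localization length that is polynomial in $1/\mu$. The exponent does not
matter, and we fix
\[
p=400,\qquad\gamma=1/25 .
\]

\begin{thm}\label{locthm}
Almost surely the modes form a basis, and there are $x_j\in\Z$ and $L_*=L_*(m)$ such that
\[
\|{\bf 1}_{\{|x-x_j|\ge d\}}\pi_j\|\le e^{-d^\gamma}\qquad\text{for all $j$ and all }
d\ge\max(L_*,\mu_j^{-p},|x_j|/2).
\]
\end{thm}

Related estimates are known, cf.\ \cite{BHO19,LWZ26}. We give a short proof of the form
we need. It uses the expansion of Pastur and Figotin \cite{PF92} and an elimination of
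the energy in the spirit of \cite{BS00}. We begin with two lemmas.

\begin{lem}\label{ldlem}
For large $n$, all $E\in[n^{-1/10},E_+]$ and all unit vectors $v\in\R^2$,
\[
\PP\big(|T_{n,0}(E)v|\le e^{n^{2/3}}\big)\le e^{-n^{2/3}} .
\]
\end{lem}

\begin{proof}
We first find, for each $E>0$, a norm with $c\sqrt E|v|\le|v|_E\le2|v|$ and an integer
$n_E\le C/E$ such that
\begin{equation}\label{drift}
\EE\log\big(|T_{n_E,0}v|_E/|v|_E\big)\ge1\qquad\text{for all }v\ne0 .
\end{equation}

Let $E$ be small, $\bar m=\EE m_0$ and $2\cos\kappa=2-E\bar m$, so that
$\kappa\asymp\sqrt E$. Put $Z_x=e^{i\kappa}\phi(x)-\phi(x-1)$,
$|\vec\phi(x)|_E=|Z_x|$ and $\vartheta_x=\arg Z_x$. Then \eqref{rec} reads
\[
Z_{x+1}=e^{i\kappa}Z_x\big(1-g_x\sin\vartheta_x\,e^{-i\vartheta_x}\big),\qquad
g_x=E(m_x-\bar m)/\sin\kappa .
\]
The variable $g_x=O(\kappa)$ is centered and independent of $\vartheta_x$, and
$\EE g_x^2\asymp\kappa^2$. Expanding the logarithm gives
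\begin{align*}
\EE\log|Z_{x+1}/Z_x|&=\tfrac18\,\EE g_0^2\;
\EE(1-2\cos2\vartheta_x+\cos4\vartheta_x)+O(\kappa^3),\\
\EE e^{ij\vartheta_{x+1}}&=e^{ij\kappa}\,\EE e^{ij\vartheta_x}+O(\kappa^2),\qquad j=2,4 .
\end{align*}
Summing the second relation yields
$|\sum_{0\le x<n}\EE e^{ij\vartheta_x}|\le C(\kappa^{-1}+n\kappa)$. Hence
\[
\EE\log|Z_n/Z_0|\ge c\kappa^2n-C(\kappa+n\kappa^3).
\]
This proves \eqref{drift} for $E$ below some $E_0>0$.

For $E\in[E_0,E_+]$ we use the Euclidean norm. At fixed $E$, \eqref{rec} is an Anderson
model. By Furstenberg's theorem, $n^{-1}\EE\log|T_{n,0}v|$ tends to a positive limit,
uniformly in unit vectors $v$ \cite[Part A, Chapters II and III]{BL85}. So the left side of
\eqref{drift} is at least $2$ for some $n_E$. By continuity in $E$ and compactness,
finitely many values of $n_E$ suffice.

Now cut $[0,n)$ into $N=\lfloor n/n_E\rfloor\ge cn^{9/10}$ blocks and a remainder.
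The increments of $\log|T_{\cdot,0}v|_E$ over the blocks have conditional mean at least
$1$ and are bounded by $Cn_E$. By Azuma's inequality their sum exceeds $N/2$, except with
probability $e^{-cN/n_E^2}\le e^{-c'n^{7/10}}$. The remainder and the change of norm
contribute $O(n^{1/10})$.
\end{proof}

Let $\mathfrak q_{x,n}(E)$ be the least eigenvalue of the $2\times2$ matrix
$\mathcal Q_{x,n}(E)=\sum_{|x'-x|\le n}T_{x',x}^\top T_{x',x}$.
Every solution of \eqref{rec} satisfies
\begin{equation}\label{qineq}
\mathfrak q_{x,n}(E)\,|\vec\phi(x)|^2\le\sum_{|x'-x|\le n}|\vec\phi(x')|^2 .
\end{equation}

\begin{lem}\label{qlem}
For large $n$ and $E\in[n^{-1/25},E_+]$, we have
$\PP(\mathfrak q_{x,n}(E)<e^{n^{1/4}})\le e^{-n^{1/4}}$.
\end{lem}

\begin{proof}
Let $n'=\lfloor\sqrt n\rfloor$, $T_-=T_{x-n,x}$ and $T_+=T_{x+n',x}$. These matrices are
independent. Let $v_*$ be a unit vector minimizing $|T_-v|$. Since
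$\|T_-\|=\|T_-^{-1}\|$, Lemma~\ref{ldlem} gives
\[
\|T_-\|\ge e^{n^{2/3}},\qquad |T_+v_*|\ge e^{(n')^{2/3}},
\]
except with probability $e^{-n^{1/4}}$. Assume both bounds. A unit vector $v$ with
$|T_-v|\le e^{n^{1/4}}$ is then within $2e^{n^{1/4}-n^{2/3}}$ of $\pm v_*$.
As $\|T_+\|\le e^{C\sqrt n}$, it satisfies $|T_+v|\ge e^{n^{1/4}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{locthm}]
For a large integer $L$, let $n=\lfloor L^{1/5}\rfloor$ and
\[
\mathcal B_{x_0,L}=\{E\in[L^{-1/150},E_+]:\ \mathfrak q_{x_0,L}(E)<e^{L^{1/4}}\}.
\]
This set is determined by the signs of the trace and determinant of
$\mathcal Q_{x_0,L}-e^{L^{1/4}}$, which are polynomials of degree at most $4L$.
So it is a union of at most $CL$ intervals. By Lemma~\ref{qlem} and Markov's inequality,
its measure is at most $e^{-L^{1/4}/2}$, except with probability $Ce^{-L^{1/4}/2}$.

If $2L\le|x-x_0|\le3L$, the function $\mathfrak q_{x,n}$ is independent of
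$\mathcal B_{x_0,L}$, and its Lipschitz constant is at most $e^{Cn}$. Apply
Lemma~\ref{qlem} at the midpoints of the intervals, and then the Borel--Cantelli lemma.
Almost surely, for all large $L$,
\begin{equation}\label{alt}
\mathfrak q_{x,n}\ge\tfrac12e^{n^{1/4}}\ \text{ on }\mathcal B_{x_0,L}\qquad
\text{whenever }|x_0|\le L^2,\ 2L\le|x-x_0|\le3L .
\end{equation}

Let $\phi\neq0$ be a polynomially bounded solution with $E>0$. By \eqref{qineq},
$E\in\mathcal B_{0,L}$ for all large $L$. Then \eqref{alt} and \eqref{qineq} give
$\phi\in\ell^2$. By Shnol's theorem, spectrally almost every energy of the Jacobi matrix
$\mathcal L=m^{-1/2}(-\Delta)m^{-1/2}$ admits a polynomially bounded solution.
Since $0$ is not an eigenvalue, $\mathcal L$ has pure point spectrum.

Let $x_j$ maximize $|\vec\phi_j|$. Then $\mathfrak q_{x_j,L}(\mu_j^2)\le2L+1$ for all $L$.
Take $d$ as in the theorem, $|x-x_j|\ge d-1$ and $L=\lfloor|x-x_j|/2\rfloor$. If $L_*$ is
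large, then $|x_j|\le L^2$ and $\mu_j^2\ge L^{-1/150}$. So \eqref{alt} and \eqref{qineq}
give $|\vec\phi_j(x)|\le e^{-|x-x_j|^{1/21}}$. Sum over $x$ and use $\mu_j^{-1}\le d$.
\end{proof}

Define the {\it size} of a mode, and the set of modes {\it active} at scale $L$, by
\[
R_j=\max(|x_j|,2\mu_j^{-p}),\qquad \cA(L)=\{j:\ |x_j|\le2\max(L,\mu_j^{-p})\}.
\]
Put $\Pi(L)=\sum_{j\in\cA(L)}\pi_j$. These projections increase strongly to the identity.

\begin{cor}\label{loccor}
Almost surely, for all large $L$:
\begin{itemize}
\item[(a)] If $R_j\le L$, then $\|(1-\chi_{2L})\pi_j\|\le e^{-L^\gamma}$.
There are at most $CL$ such $j$.
\item[(b)] If $j\in\cA(L)$ and $\mu_j\ge\eta$, then $R_j\le2\max(L,\eta^{-p})$.
\item[(c)] $\|(1-\Pi(L))\chi_L\|\le e^{-L^\gamma/2}$.
\end{itemize}
\end{cor}

\begin{proof}
For (a), take $d=L$ in Theorem~\ref{locthm} and use Bessel's inequality.
Part (b) follows from the definitions. If $j\notin\cA(L)$, then $R_j=|x_j|>2L$, and the
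choice $d=R_j/2$ gives $\|\chi_L\pi_j\|\le e^{-(R_j/2)^\gamma}$. Summing with the count
in (a) gives (c).
\end{proof}

\subsection{Analysis of the harmonics}
We now bound integer combinations of the frequencies from below.

\begin{thm}\label{harthm}
For every $\beta\ge1$ there is $C_\beta\geq 1$ such that, almost surely, for all large $R$,
\[
\Big|\sum_{i=1}^\beta k_i\mu_{j_i}\Big|\ge R^{-C_\beta}
\]
whenever $j_1,\dots,j_\beta$ are distinct modes of size at most $R$, $k\in\Z^\beta$ and
$0<|k|\le R$.
\end{thm}

The main ingredient is a deterministic lemma on squares of solutions.

\begin{lem}\label{sqlem}
Let $\ell=\ell(\beta)$. There are a nonzero polynomial $\mathcal P$ in $\ell$ variables
and constants $c,N>0$ with the following property. Let $m_1,\dots,m_\ell\in[m_-,m_+]$,
let $\psi_1,\dots,\psi_\beta$ be real solutions of \eqref{rec} with energies
$E_1,\dots,E_\beta$, and let $c_i\in\R$. Then
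\[
\max_{1\le x\le\ell}\Big|\sum_ic_i\psi_i(x)^2\Big|\ge
c\,\Big|\mathcal P(m_1,\dots,m_\ell)\prod_iE_i\prod_{i<i'}(E_i-E_{i'})\Big|^N
\sum_i|c_i|\,|\vec\psi_i(1)|^2 .
\]
\end{lem}

\begin{proof}
By rescaling the $\psi_i$, we may assume $c_i=\pm1$ and $\sum_i|\vec\psi_i(1)|^2=1$.
Write $f(x)=\sum_ic_i\psi_i(x)^2$. For the moment let the $E_i$ be positive and distinct,
and let the masses be arbitrary real numbers.

Fix vectors $\vec\psi_i(x)$, not all zero. We claim that $f(x),\dots,f(x+\beta)$ do not
all vanish identically as polynomials in $m_x,\dots,m_{x+\beta-1}$. The term of highest
degree in $\psi_i(x+s)$ is $(-E_i)^s\psi_i(x)\,m_x\cdots m_{x+s-1}$. Identical vanishing
would therefore imply
\[
\sum_iE_i^{2s}c_i\psi_i(x)^2=0,\qquad s=0,\dots,\beta-1 .
\]
The Vandermonde matrix $(E_i^{2s})$ is invertible, so all $\psi_i(x)=0$. The same argument
starting at $x+1$ gives $\psi_i(x+1)=0$ for all $i$. Then all solutions vanish, and the
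claim follows.

Split $m_1,\dots,m_{\ell-1}$ into $3\beta+1$ blocks of length $\beta$, and fix the $3\beta$
parameters $(E_i,\vec\psi_i(1))$. By the claim, the equations $f(1)=\dots=f(\ell)=0$
confine each block, given the earlier ones, to a proper algebraic subset of $\R^\beta$.
So they define a set of masses of dimension at most $\ell-3\beta-1$. The union over all
parameters and signs is semi-algebraic, of dimension at most $\ell-1$. It thus lies in
the zero set of a polynomial $\mathcal P\ne0$.

Finally, consider the compact set of admissible masses, energies in $[0,E_+]$ and
normalized initial data. There the function $g=\mathcal P\prod E_i\prod(E_i-E_{i'})$
vanishes wherever $\max_x|f(x)|$ does. Both are continuous and semi-algebraic. The
{\L}ojasiewicz inequality \cite[Corollary 2.6.7]{BCR98} gives $c|g|^N\le\max_x|f(x)|$.
\end{proof}

Taking $\beta=b+2$ shows that, almost surely, any $b+2$ of the vectors
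\begin{equation}\label{wj}
w_j=\tfrac12\mu_j\big(m_x^2\phi_j(x)^2\big)_{x\in\Lambda}\in\R^\Lambda
\end{equation}
are linearly independent. Also $w_j\to0$ as $j\to\infty$, by Bessel's inequality.

\begin{proof}[Proof of Theorem~\ref{harthm}]
It suffices to treat integers $R$. Let $\mathcal L_R$ and $\Delta_R$ be the restrictions
of $\mathcal L$ and $\Delta$ to $[-4R,4R]$, and let $\eta=R^{-C'}$ with $C'$ large.
Let $\mathcal G_R$ be the event that
\begin{itemize}
\item each eigenvalue $E\ge1/R$ of $\mathcal L_R$ is at distance at least $\eta$ from
the others;
\item $|\mathcal P|\ge\eta$ on every $\ell(\beta)$ consecutive masses in $[-4R,4R]$.
\end{itemize}

We check that $\PP(\mathcal G_R)\ge1-R^{-2}$. Minami's estimate \cite{Min96} concerns an
Anderson Hamiltonian on $n$ sites with single-site density at most $\varrho$. It bounds
the probability of two eigenvalues in an interval $I$ by $C(\varrho n|I|)^2$. Suppose
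$\mathcal L_R$ has two eigenvalues within $2\eta$ of some $E_0\ge1/(2R)$. Then
$-\Delta_R-E_0m$ has two eigenvalues within $2m_+\eta$ of $0$. This has probability at
most $CR^4\eta^2$, and $C/\eta$ values of $E_0$ suffice. The second condition fails with
probability at most $CR\eta^c$, by the sublevel set bound for a nonzero polynomial.

Fix $k$ and $\beta$ distinct labels of the ordered eigenvalues of $\mathcal L_R$. Call
these eigenvalues $E_i$, with unit eigenvectors $\sqrt m\,\psi_i$, and put
$f=\sum k_i\sqrt{E_i}$. Let $\mathcal E\subset\mathcal G_R$ be the event that
$E_i\ge1/R$ and $\max_{|x|\le2R}|\psi_i(x)|\ge1/R$ for all $i$. First order perturbation
theory gives
\[
\partial f/\partial m_x=-\tfrac12\sum_ik_i\sqrt{E_i}\,\psi_i(x)^2 .
\]
Apply Lemma~\ref{sqlem} on a window starting at a site $|x|\le 2R$ where
$|k_i\psi_i(x)|\ge1/R$ for some $i$. At each point of $\mathcal E$ we obtain a site $x$
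with $|\partial f/\partial m_x|\ge R^{-C}$.

Because of the gaps, the second derivatives of $f$ are polynomially bounded in $R$ on a
polynomially small neighborhood of $\mathcal E$. Fix $x$ and all other masses, and cut
$[m_-,m_+]$ into intervals of length $R^{-C''}$ with $C''$ large. If such an interval
contains a point of $\mathcal E$ with $|\partial f/\partial m_x|\ge R^{-C}$, then half of
this bound holds on the whole interval. Summing over the intervals and over $x$, we get
\[
\PP(\mathcal E\cap\{|f|<t\})\le R^{C}t\qquad(t>0),
\]
with a new $C$. There are at most $CR^{2\beta}$ choices of $k$ and labels. So, if
$C_\beta$ is large, almost surely for all large $R$ the event $\mathcal G_R$ holds and
none of the events $\mathcal E\cap\{|f|<2R^{-C_\beta}\}$ does.

If $R_j\le R$, then $\mu_j^2\ge2/R$. By Corollary~\ref{loccor}(a),
$\chi_{2R}\sqrt m\,\phi_j$ is an approximate eigenvector of $\mathcal L_R$ with error
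$Ce^{-R^\gamma}$. On $\mathcal G_R$, an eigenpair of $\mathcal L_R$ therefore lies within
$Ce^{-R^\gamma}/\eta$ of $(\mu_j^2,\sqrt m\,\phi_j)$. By orthogonality, distinct modes
give distinct eigenpairs. These satisfy the conditions defining $\mathcal E$, and the
theorem follows.
\end{proof}

\begin{cor}\label{harcor}
Almost surely, for all large $L$ and $0<|k|\le L$, we have
$|k\cdot\omega^{(0)}|\ge L^{-C_b}$ and
\[
|k\cdot\omega^{(0)}+\nu-\nu'|\ge L^{-C}\qquad\text{for all }
\nu,\nu'\in\{0\}\cup\{\pm\mu_j:\ j\in\cA(L)\setminus S\}.
\]
\end{cor}

\begin{proof}
The first bound is Theorem~\ref{harthm}. For the second we may assume $|\nu|\ge|\nu'|$.
It is clear if $|\nu|\le L^{-C_b}/4$. Otherwise, by Corollary~\ref{loccor}(b), $\nu$
belongs to a mode of size polynomial in $L$. Theorem~\ref{harthm} then gives
$|k\cdot\omega^{(0)}+\nu|\ge L^{-C'}$. This settles the case $|\nu'|\le L^{-C'}/2$.
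In the remaining case $\nu'$ also belongs to a mode of polynomial size, and
Theorem~\ref{harthm} applies to the whole sum.
\end{proof}

\section{Nonlinear Analysis}

Fix $m$ with all the almost sure properties of sect.~3. Constants may now depend on $m$,
$S$, $A$ and $W$, but not on $\eps$ or on the step $n$. We always take $\eps$ small enough.

\subsection{Scales and truncations}
Let
\[
\cD(s,\rho)=\{(\theta,I,z):\ |\im\theta|<s,\ |I|<\rho^2,\ \|z\|<\rho\}.
\]
Fix $\rho_0\in(0,1)$ with $\rho_0^2\le\min_{l\in S}\mu_l/16$. Let $\eps_0=C_*\eps$, with
$C_*\ge1$ chosen below, and define
\begin{gather*}
\eps_n=\eps_0^{(6/5)^n},\qquad \lambda_n=\log(1/\eps_n),\qquad
\delta_n=\eps_n^{1/30},\qquad \rho_{n+1}=\eps_n^{1/4}\rho_n,\\
K_n=\lambda_n^6,\qquad \eta_n=K_n^{-(2C_b+b+5)},\qquad L_n=\eta_n^{-2p},\\
s_n=\tfrac12+2^{-n-1},\qquad \tau_n=(s_n-s_{n+1})/4 .
\end{gather*}
The same formulas define $L_{-1}$. At step $n$, we write $X\lesssim X'$ for
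$X\le\lambda_n^CX'$. Thus $K_n,L_n,\eta_n^{-1},\tau_n^{-1}\lesssim1$. We also have
\[
K_n\tau_n\ge\lambda_n^2,\qquad L_n\ge4L_{n-1},\qquad L_{n-1}\ge(8/\eta_n)^p,\qquad
L_{n-1}^\gamma\ge\lambda_n^2 .
\]
Since $\rho_n=\rho_0(\eps_n/\eps_0)^{5/4}$,
\begin{equation}\label{rho}
\rho_n\ge\eps_n^{5/4},\qquad \eps\rho_n\le\eps_n,\qquad
\eps\rho_{n+1}\le\eps_0^{1/20}\eps_{n+1}.
\end{equation}
Put $\cD_n=\cD(s_n,\rho_n)$ and $\cD_n^*=\cD(s_n,\rho_0s_n)$.

Let $\Pi_n=\Pi(L_n)$ and $\Pi_n'=\Pi_n-\sum_{l\in S}\pi_l$. For small $\eps$ we have
$S\subset\cA(L_{-1})$, so $\Pi_n'$ is a projection. Call its range $Z_n$.
The truncated Hamiltonians are
\[
H_n(y)=\tfrac12\langle y,y\rangle+G_n(\Pi_ny),\qquad
G_n(y)=\tfrac\eps2\langle T_\xi y,y\rangle+\eps^{-2}\sum_{|x|\le L_n}V(\eps r_x).
\]

By Corollary~\ref{loccor}, $J$ is compact on $Z_n$. The positive eigenvalues
$\nu_1^0>\nu_2^0>\cdots$ of $iJ$ on $Z_n$ satisfy
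\begin{equation}\label{count}
\#\{i:\ \nu_i^0\ge t\}\le C\max(L_n,t^{-p}).
\end{equation}
Let $B$ be a small real symmetric operator on $Z_n$, and put $Q=1+B$. The self-adjoint
operator $iQ^{1/2}JQ^{1/2}$ has eigenvalues $\pm\nu_i$, with
$\nu_1\ge\nu_2\ge\dots>0$. By the min-max principle,
\begin{equation}\label{minmax}
|\nu_i-\nu_i^0|\le\|B\|\nu_i^0 .
\end{equation}
We write $\Sigma_n(B)$ for the set consisting of $0$, all $\pm\nu_i$ and all $\pm\nu_i^0$.

\subsection{The Inductive Theorem}
Put $h_{-1}=1/2$ and $h_n=\delta_n^2$ for $n\ge0$. Given a set $\cO_n$ of parameters,
let $\cU_n$ be its complex $h_n$-neighborhood.

\begin{thm}\label{indthm}
There are compact sets $\cO_{-1}\supset\cO_0\supset\cO_1\supset\cdots$ and objects
$\Phi_n,N_n,P_n$, $n\ge0$, with the properties below. The objects are holomorphic in their
variables and in $\zeta\in\cU_{n-1}$, and real for real arguments.
\begin{itemize}
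\item[{\bf(Hi)}] $\Phi_n:\cD_n^*\to Y$ is Poisson. The map $\Phi_n-(1-\Pi_n)z$ has values
in $\Pi_nY$ and depends on $z$ only through $\Pi_nz$. For $n\ge1$,
$\Phi_n=\Phi_{n-1}\circ\Psi_{n-1}$, where $\Psi_{n-1}$ maps $\cD_n^*$ into $\cD_{n-1}^*$
and $\cD_n$ into $\cD_{n-1}$, and
\[
\|\Psi_{n-1}-{\rm id}\|_{C^1}\le\eps_{n-1}^{19/20}.
\]
\item[{\bf(Hii)}] $H_n\circ\Phi_n=N_n+P_n$, where
\[
N_n={\rm const}+\omega_n\cdot I+\tfrac12\langle(1+B_n)z,z\rangle,\qquad
B_n=B_n^\top=\Pi_n'B_n\Pi_n' .
\]
The function $P_n$ depends on $z$ only through $\Pi_nz$, and $|P_n|\le\eps_n\rho_n^2$ on
$\cD_n$. We have $\omega_0=\omega^{(0)}$ and $B_0=0$. For $n\ge1$, the increments
$\omega_n-\omega_{n-1}$ and $B_n-B_{n-1}$ are the $\theta$-averages of $\partial_IP_{n-1}$
and $\nabla_z^2P_{n-1}$ at $I=0$, $z=0$.
\item[{\bf(Hiii)}] $\|(1-\chi_{L_{n-1}})\Phi_n(\theta,0,0)\|\le\rho_n$ for
$|\im\theta|<s_n$.
\item[{\bf(Hiv)}] $\cO_n$ is the set of $\zeta\in\cO_{n-1}$ such that
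\begin{equation}\label{mel}
|k\cdot\omega_n|\ge\eta_n,\qquad|k\cdot\omega_n+\nu-\nu'|\ge\delta_n
\end{equation}
for all $0<|k|\le K_n$ and $\nu,\nu'\in\Sigma_n(B_n)$. It satisfies
$\meas(\cO_{n-1}\setminus\cO_n)\le2^{-n-1}\eps$.
\end{itemize}
\end{thm}

For $n=0$ we take $\Phi_0$ from \eqref{Phi0} and $P_0=G_0(\Pi_0\Phi_0)$. Then
$|P_0|\le C\eps$, with $C$ independent of $L_0$. This gives {\bf(Hii)} and fixes $C_*$.
Property {\bf(Hi)} is clear, and {\bf(Hiii)} follows from Corollary~\ref{loccor}(a).

From now on we assume {\bf(Hi)}--{\bf(Hiii)} up to step $n$, and {\bf(Hiv)} up to step
$n-1$. By {\bf(Hi)}, $D\Phi_n$ and its inverse are bounded uniformly in $n$.
By {\bf(Hii)}, the increments from step $j$ to step $j+1$ are $O(\eps_j)$ on $\cU_{j-1}$.
Hence
\begin{equation}\label{close}
|\omega_n-\omega^{(0)}|+\|B_n\|\le C\eps .
\end{equation}
By Cauchy's estimate, these increments have Lipschitz constant $O(\eps_j/h_{j-1})$ on the
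$(h_{j-1}/2)$-neighborhood of $\cO_{j-1}$. Note that
\begin{equation}\label{lip}
\eps_0/h_{-1}\le C\eps,\qquad\sum_{j\ge1}\eps_j/h_{j-1}\le\eps^{11/10}.
\end{equation}

\subsection{Extraction of parameters}
We prove {\bf(Hiv)} at step $n$. Call a {\it branch} any of the functions $0$,
$\pm\nu_i^0$, $\pm\nu_i(\zeta)$ on $\cO_{n-1}$ that make up $\Sigma_n(B_n)$.
Branches are continuous, so $\cO_n$ is compact.

\begin{lem}\label{trlem}
Let $n\ge1$ and $k\ne0$, and let $\nu,\nu'$ be branches. For all $t>0$,
\[
\meas\{\zeta\in\cO_{n-1}:\ |k\cdot\omega_n+\nu-\nu'|<t\}\le Ct/\eps .
\]
\end{lem}

\begin{proof}
Here $o(1)$ refers to $\eps\to0$, and is uniform in all other quantities. The part of
$P_0$ that depends on $\xi$ is $\frac\eps2\langle T_\xi\Pi_0\Phi_0,\Pi_0\Phi_0\rangle$.
It contributes $\eps\,\xi\cdot w_l$ to the $l$-th component of $\omega_1$, with $w_l$ as
in \eqref{wj}. It contributes $\eps\Pi_0'T_\xi\Pi_0'$ to $B_1$.

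Let $\zeta=(\xi,a)$ and $\zeta'=(\xi+h\hat\xi,a)$ lie in $\cO_{n-1}$, where $h>0$ and
$\hat\xi$ is a Euclidean unit vector. By \eqref{lip},
\begin{align}
k\cdot\big(\omega_n(\zeta')-\omega_n(\zeta)\big)&=\eps h\big(\hat\xi\cdot v_k+o(1)|k|\big),
\qquad v_k=\sum_{l\in S}k_lw_l,\label{dom}\\
B_n(\zeta')-B_n(\zeta)&=\eps h\big(\Pi_0'T_{\hat\xi}\Pi_0'+o(1)\big).\label{dB}
\end{align}
Let $\mathcal W=\{0\}\cup\{w_j:j\notin S\}$. We claim that each branch $\nu$ has a vector
$w\in\mathcal W$, independent of $\zeta,\zeta'$ and $\hat\xi$, such that
\begin{equation}\label{dnu}
|\nu(\zeta')-\nu(\zeta)|\le\eps h\big(|\hat\xi\cdot w|+o(1)\big).
\end{equation}

Only $\nu=\nu_i$ needs proof. Interpolate $Q$ linearly between $1+B_n(\zeta)$ and
$1+B_n(\zeta')$. By Rellich's theorem, $\nu_i$ is continuous and piecewise analytic along
the segment. Its derivative is
\[
\dot\nu_i=\nu_i\,\frac{\langle\dot Q\psi,\bar\psi\rangle}{\langle Q\psi,\bar\psi\rangle},
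\qquad\text{where }\ iJQ\psi=\nu_i\psi,\quad\psi\in Z_n,\quad\|\psi\|=1 .
\]
If $\nu_i^0\le2\sqrt\eps$, this gives \eqref{dnu} with $w=0$. Otherwise we use
$\|(iJ-\nu_i^0)\psi\|\le C\eps$. It shows that $\psi$ is within $C\sqrt\eps$ of the closed
span of the vectors
\[
\psi_j=({\bf e}_j-i{\bf f}_j)/\sqrt2,\qquad j\notin S,\quad|\mu_j-\nu_i^0|\le\sqrt\eps .
\]
The series $\sum_j\|{\bf 1}_\Lambda\pi_j\|^2$ converges, and the $\mu_j$ are distinct.
So its terms over a frequency interval of length $2\sqrt\eps$, with the largest one
omitted, sum to $o(1)$ uniformly in the interval. Let $j$ be the index of the largest
term. Using also Corollary~\ref{loccor}(c), we get
\[
{\bf 1}_\Lambda\Pi_0'\psi=\alpha{\bf 1}_\Lambda\psi_j+o(1),\qquad|\alpha|\le1 .
\]
Since $\mu_j\langle T_{\hat\xi}\psi_j,\bar\psi_j\rangle=\hat\xi\cdot w_j$, \eqref{dB}
yields $\dot\nu_i=\eps h(|\alpha|^2\hat\xi\cdot w_j+o(1))$. This proves \eqref{dnu}.

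The set $\mathcal K=\{sw+s'w':\ |s|,|s'|\le1,\ w,w'\in\mathcal W\}$ is compact, because
$w_j\to0$. Any $b+2$ of the $w_j$ are independent, so $v_k\notin\mathcal K$ and
$|v_k|\ge c|k|$. Hence there is $c_0>0$ with $\dist(v_k,\mathcal K)\ge c_0|k|$ for all
$k\ne0$.

Let $w,w'$ be the vectors attached to $\nu,\nu'$. Separating $v_k$ from the convex set
$[-1,1]w+[-1,1]w'$, we find a unit vector $\hat\xi$ with
\[
\hat\xi\cdot v_k\ge|\hat\xi\cdot w|+|\hat\xi\cdot w'|+c_0|k| .
\]
By \eqref{dom} and \eqref{dnu}, the function $k\cdot\omega_n+\nu-\nu'$ increases by at
least $c_0\eps h/2$ from $\zeta$ to $\zeta'$. So the set in the lemma meets each line in
the direction $\hat\xi$ in a set of diameter at most $4t/(c_0\eps)$. Fubini's theorem
completes the proof.
\end{proof}

Consider the first inequality in \eqref{mel}. If $K_n^{C_b+2}\le1/\eps$, it holds on all
of $\cO_{n-1}$, by Corollary~\ref{harcor} and \eqref{close}. Otherwise $n\ge1$, and by
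Lemma~\ref{trlem} it fails on a set of measure at most
\[
CK_n^b\eta_n/\eps\le C\eps/K_n\le2^{-n-2}\eps .
\]

Now consider the second inequality, at points where the first holds. If
$\lambda_n\le\lambda_0^2$, then $L_n\le|\log\eps|^C$. By Corollary~\ref{harcor},
\eqref{minmax} and \eqref{close}, every divisor is then at least
$L_n^{-C}-C\eps K_n\ge\delta_n$.

If $\lambda_n>\lambda_0^2$, put $t=\delta_n^{1/(4p)}$. Define the {\it height} of the
branches $\pm\nu_i$ and $\pm\nu_i^0$ to be $\nu_i^0$, and that of the zero branch to be $0$.
For $0<|k|\le K_n$, remove the parameters at which
\begin{itemize}
\item $|k\cdot\omega_n+\nu|<4t$ for some branch of height at least $\eta_n/8$, or
\item $|k\cdot\omega_n+\nu-\nu'|<\delta_n$ for two branches of height at least $t$.
\end{itemize}
By \eqref{count} and Lemma~\ref{trlem}, the removed measure is
$\lesssim(t+t^{-2p}\delta_n)/\eps$. This is at most $2^{-n-2}\eps$, because
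$\lambda_n>\lambda_0^2$.

At the remaining parameters, $|k\cdot\omega_n+\nu|\ge4t$ for {\it every} branch. Indeed, a
branch of height below $\eta_n/8$ has $|\nu|\le\eta_n/4$, and $t\ll\eta_n$. So if one of
$\nu,\nu'$ has height below $t$, then $|k\cdot\omega_n+\nu-\nu'|\ge2t\ge\delta_n$.
This proves {\bf(Hiv)}.

\subsection{Proof of the Inductive Theorem}
It remains to prove {\bf(Hi)}--{\bf(Hiii)} at step $n+1$. We drop the index $n$ from
$s,\tau,\rho,K,\delta,\eta,\omega$, and put $Q=1+B_n$. Let $\zeta\in\cU_n$, and choose
$\zeta_0\in\cO_n$ with $|\zeta-\zeta_0|<h_n$. By \eqref{lip},
\begin{equation}\label{cplx}
|\omega(\zeta)-\omega(\zeta_0)|+\|Q(\zeta)-Q(\zeta_0)\|\le\delta^2 .
\end{equation}

\smallskip
\noindent{\bf Step 1. The homological equation.}
Give $I$ weight $2$ and $z$ weight $1$. Let $P^{\le2}$ be the Taylor polynomial of $P_n$
of weight at most $2$. Its Fourier truncation is
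\[
R=\sum_{|k|\le K}e^{ik\cdot\theta}\Big(R_k^0(I)+\langle R_k^1,z\rangle
+\tfrac12\langle R_k^2z,z\rangle\Big).
\]
Here $R_k^0$ is affine, $R_k^1\in Z_n$, and $R_k^2$ is a symmetric operator on $Z_n$.
By Cauchy's estimates,
\[
\rho^{-2}|R_k^0(0)|+|\partial_IR_k^0|+\rho^{-1}\|R_k^1\|+\|R_k^2\|\le C\eps_ne^{-s|k|_1}.
\]
Let $F$ have the same form, with $0<|k|\le K$ and coefficients determined by
\begin{equation}\label{hom}
\begin{gathered}
ik\cdot\omega\,F_k^0=R_k^0,\qquad(ik\cdot\omega-QJ)F_k^1=R_k^1,\\
ik\cdot\omega\,F_k^2-QJF_k^2+F_k^2JQ=R_k^2 .
\end{gathered}
\end{equation}

At $\zeta_0$, the three operators on the left have inverses of norm at most $C/\delta$.
To see this, let $\tilde J=Q^{1/2}JQ^{1/2}$. The first two bounds follow from \eqref{mel}
and $QJ=Q^{1/2}\tilde JQ^{-1/2}$. The substitution $F_k^2=Q^{1/2}XQ^{1/2}$ conjugates the
third operator to
\[
X\mapsto i\big[(k\cdot\omega+i\tilde J)X-X(i\tilde J)\big].
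\]
We use the following theorem \cite{BDM83}. If the spectra of bounded self-adjoint
operators $A_1,A_2$ are at distance at least $\delta$, then $X\mapsto A_1X-XA_2$ is
invertible on the bounded operators, and its inverse has norm at most $C/\delta$ with $C$
absolute. The hypothesis holds by \eqref{mel}.

By \eqref{cplx} and a Neumann series, the three bounds persist at $\zeta$. So $F$ is
holomorphic on $\cU_n$. By uniqueness, $F$ is real for real arguments and $F_k^2$ is
symmetric. Define
\[
\cX=\JJ\nabla F-(0,0,Q^{-1}R_0^1),\qquad
[R]=R_0^0(I)+\tfrac12\langle R_0^2z,z\rangle .
\]
By \eqref{hom}, the derivative of $N_n$ along the vector field $\cX$ is
\begin{equation}\label{XN}
\cX N_n=-\omega\cdot\partial_\theta F+\langle Qz,J\nabla_zF\rangle
-\langle R_0^1,z\rangle=[R]-R .
\end{equation}
The constant part of $\cX$ need not lie in the range of $\JJ$. Still,
$D\cX=\JJ\nabla^2F$, so the flow $\Psi^t$ of $\cX$ preserves $\JJ$.

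\smallskip
\noindent{\bf Step 2. The new error.}
On $\cD(s-\tau,\rho)$, the three components of $\cX$ are $\lesssim\eps_n/\delta$,
$\eps_n\rho^2/\delta$ and $\eps_n\rho/\delta$, respectively. On $\cD(s-\tau,\rho_0)$, both
$\cX$ and $D\cX$ are $\lesssim\eps_n/\delta$. So for $0\le t\le1$, $\Psi^t$ maps
\[
\cD(s-2\tau,\rho/4)\to\cD(s-\tau,\rho/2),\qquad
\cD(s-2\tau,\rho_0s_{n+1})\to\cD(s-\tau,\rho_0s_n).
\]
It fixes $(1-\Pi_n)z$, and its other components do not depend on $(1-\Pi_n)z$. With
$\Psi_n=\Psi^1$ and $\Phi_{n+1}=\Phi_n\circ\Psi_n$, we obtain {\bf(Hi)}.

Put $N_{n+1}=N_n+[R]$. Taylor's formula and \eqref{XN} give
\begin{equation}\label{tilP}
H_n\circ\Phi_{n+1}=N_{n+1}+\tilde P,\qquad\tilde P=(P_n-P^{\le2})+P',
\end{equation}
where
\[
P'=P^{\le2}-R+\int_0^1\Big(\cX\big((1-t)([R]-R)+P_n\big)\Big)\circ\Psi^t\,dt .
\]
By Cauchy's estimates and $K\tau\ge\lambda_n^2$, we have
$|P'|\lesssim\eps_n^2\rho^2/\delta$ on $\cD(s-2\tau,\rho/4)$. On $\cD_{n+1}$,
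\[
|P_n-P^{\le2}|\le2\eps_n^{3/4}\cdot\eps_n\rho^2=2\eps_n^{5/4}\rho_{n+1}^2 .
\]
Therefore
\begin{equation}\label{err}
|\tilde P|\le\tfrac12\eps_{n+1}\rho_{n+1}^2\qquad\text{on }\cD_{n+1}.
\end{equation}
The full gradient of $P_n-P^{\le2}$ vanishes at $I=0$, $z=0$. So on the torus we have the
sharper bound
\begin{equation}\label{grad}
\|\nabla\tilde P(\theta,0,0)\|\lesssim\eps_n^2/\delta,\qquad|\im\theta|<s-3\tau .
\end{equation}

\smallskip
\noindent{\bf Step 3. Decay of the new torus.}
Let $y(\theta)=\Phi_{n+1}(\theta,0,0)\in\Pi_nY$, for $|\im\theta|<s-3\tau$. Since
$\Psi_n(\theta,0,0)\in\cD_n$, property {\bf(Hiii)} at step $n$ gives
\begin{equation}\label{old}
\|(1-\chi_{L_{n-1}})y\|\le C\rho .
\end{equation}
Since $\Phi_{n+1}$ is Poisson, \eqref{tilP} implies
\[
\omega_{n+1}\cdot\partial_\theta y=D\Phi_{n+1}\,\JJ\nabla N_{n+1}
=J\big(\nabla H_n(y)-(D\Phi_{n+1}^\top)^{-1}\nabla\tilde P\big).
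\]
Put $g=\chi_{L_{n-1}}\nabla G_n(y)$, so that $\|g\|\le1$. By \eqref{old}, the rest of
$\nabla G_n(y)$ has norm at most $C\eps\rho^2$. Using \eqref{grad} and \eqref{rho}, we
arrive at
\[
\omega_{n+1}\cdot\partial_\theta y=J(y+\Pi_ng+g'),\qquad
\|g'\|\lesssim\eps_n^{3/4}\rho/\delta .
\]

Let $|k|\le K$, $\sigma=k\cdot\omega_{n+1}(\zeta)$ and
$\sigma_0=k\cdot\omega_n(\zeta_0)\in\R$. Then $|\sigma-\sigma_0|\le\delta/2$.
Taking Fourier coefficients, we get
\begin{equation}\label{yk}
\Pi_n'y_k=\varphi(-iJ)\Pi_n'(g_k+g_k'),\qquad\varphi(\nu)=\frac{\nu}{\sigma-\nu}.
\end{equation}
For $k=0$ this holds with $\varphi=-1$, because $J$ is injective. In all cases
$\|\varphi(-iJ)\Pi_n'\|\le C/\delta$, by \eqref{mel}.

We approximate $\varphi$ by a polynomial. For $k=0$ put $\tilde\varphi=-1$.
For $k\ne0$ put
\[
\tilde\varphi(\nu)=\varphi(\nu)\Big[1-\big(1-K^{-4}(\sigma-\nu)^2\big)^N\Big],\qquad
N=\lfloor L_{n-1}\rfloor .
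\]
Its degree is at most $2N$, so $\tilde\varphi(-iJ)g_k$ is supported in
$|x|\le3L_{n-1}\le L_n$. For real $\nu$ with $|\nu|\le\|J\|$,
\[
|1-K^{-4}(\sigma-\nu)^2|\le1-K^{-4}(\sigma_0-\nu)^2+\delta .
\]
We have $N\delta\le1$ and $N\eta^2K^{-4}\ge\lambda_n^2$, and $|\sigma_0|\ge\eta$ if
$k\neq0$. It follows that
\[
|\tilde\varphi(\nu)|\le CN\ \text{ for }|\nu|\le\|J\|,\qquad
|\varphi(\nu)-\tilde\varphi(\nu)|\le\eps_n^{10}\ \text{ for }|\nu|\le\eta/2 .
\]

The operator $\Gamma=\varphi(-iJ)\Pi_n'-\tilde\varphi(-iJ)$ commutes with every $\pi_j$ and
has norm at most $C/\delta$. Split $\Gamma g_k=\sum_j\pi_j\Gamma g_k$ into three parts.
\begin{itemize}
\item The modes $j\notin\cA(L_{n-1})$ contribute at most $\eps_n^{10}\|g_k\|$, by
Corollary~\ref{loccor}(c).
\item The modes $j\in\cA(L_{n-1})$ with $\mu_j\le\eta/2$ lie in $Z_n$. On them
$\Gamma=(\varphi-\tilde\varphi)(-iJ)$, so they contribute at most $\eps_n^{10}\|g_k\|$.
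\item The other modes have size at most $2L_{n-1}$, by Corollary~\ref{loccor}(b).
By Corollary~\ref{loccor}(a), they contribute at most $\eps_n^{10}\|g_k\|$ in the region
$|x|>L_n$.
\end{itemize}
The last argument also applies to the components $\pi_ly_k$, $l\in S$. So \eqref{yk} gives
\[
\|(1-\chi_{L_n})y_k\|\le C\eps_n^{10}(\|g_k\|+\|y_k\|)+C\|g_k'\|/\delta,\qquad|k|\le K .
\]
For $|k|>K$ we use $\|y_k\|\le Ce^{-(s-3\tau)|k|_1}$. Summing the Fourier series on
$|\im\theta|<s_{n+1}$, we find
\[
\|(1-\chi_{L_n})y(\theta)\|\lesssim\eps_n^{10}+\eps_n^{3/4}\rho/\delta^2 .
\]
Hence the left side is at most $\eps_n^{1/4}\rho=\rho_{n+1}$. This is {\bf(Hiii)}.

\smallskip
\noindent{\bf Step 4. Adding the next shell.}
Put $P_{n+1}=\tilde P+(H_{n+1}-H_n)\circ\Phi_{n+1}$. By {\bf(Hi)}, it depends on $z$ only
through $\Pi_{n+1}z$. For $y'=\Phi_{n+1}(\theta,I,z)$ with $(\theta,I,z)\in\cD_{n+1}$, write
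\[
(H_{n+1}-H_n)(y')=(G_{n+1}-G_n)(\Pi_{n+1}y')+\big[G_n(\Pi_{n+1}y')-G_n(\Pi_ny')\big].
\]
The function $G_n$ involves only the sites $|x|\le L_n$. So the bracket is at most
$\eps_n^{10}$, by Corollary~\ref{loccor}(c).

Next, $\Pi_{n+1}y'=y(\theta)+O(\rho_{n+1})$. By Step 3, this vector has norm at most
$C\rho_{n+1}$ in the region $|x|>L_n$. By \eqref{rho}, the first term is thus at most
\[
C\eps\rho_{n+1}^3\le C\eps_0^{1/20}\eps_{n+1}\rho_{n+1}^2 .
\]
Together with \eqref{err}, this gives {\bf(Hii)}. Theorem~\ref{indthm} is proved.
\hfill$\square$

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{pthm}]
Let $\cO=\bigcap_n\cO_n$. Its complement in $\cO_{-1}$ has measure at most $\eps$.
For $\zeta\in\cO$, we have $\omega_n\to\omega$ and $1+B_n\to Q$, and $\Phi_n\to\Phi$
uniformly on $\cD(1/2,\rho_0/2)$. The map $\Phi$ is Poisson, and $D\Phi$ has a bounded
inverse. For $0<|k|\le K_n$ we have $|k\cdot\omega|\ge\eta_n/2$. Since $K_{n+1}\le3K_n$,
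the vector $\omega$ is Diophantine.

The functions $H_n\circ\Phi_n$ are uniformly bounded and converge pointwise to
$H\circ\Phi$. By Vitali's theorem their directional derivatives converge as well.
So {\bf(Hii)} gives
\[
H\circ\Phi={\rm const}+\omega\cdot I+\tfrac12\langle Qz,z\rangle
+O(|I|^2+|I|\|z\|+\|z\|^3).
\]
Thus $y(\theta)=\Phi(\theta,0,0)$ is an invariant torus with frequency $\omega$.
Let $u$ be the corresponding torus under \eqref{var}. It satisfies (1).

The linearized equations have the form
\[
\dot I=0,\qquad\dot z=JQz+O(|I|),\qquad\dot\theta=O(|I|+\|z\|).
\]
The group $e^{tJQ}$ is bounded, since it preserves the positive form
$\langle Qz,z\rangle$. This proves (4).

By {\bf(Hi)} and Cauchy's estimate on $\cU_n$, the supremum norm and the Lipschitz
constant of $y-\Phi_0(\cdot,0,0)$ are at most
\[
C\sum_{n\ge0}\eps_n^{19/20}/h_n\le C\eps^{5/6}.
\]
As $m^\xi=m+O(\eps)$, this gives the stated bound on $u-\eps u^{(0)}$.

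Finally, $y(\theta)$ lies in the closure of $\Phi_n(\cD_n)$ for every $n$. So
{\bf(Hiii)} gives $\|(1-\chi_{L_{n-1}})y\|\le C\rho_n$. Write $L_n=\lambda_n^D$, where $D$
is deterministic. For $n\ge1$ and $L_{n-1}<|x|\le L_n$, we obtain
\[
|y_x|\le C\eps_n^{1/6}\le Ce^{-|x|^{1/D}/6}.
\]
For $|x|\le L_0$ the same bound follows from the decay of the $\phi_l$, because
$\eps^{5/6}\le e^{-|x|^{1/D}/6}$ there. This proves (3) with $c=1/(2D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm}]
It is enough to treat integers $A$. Cover $(\ell^2)^b$ by countably many products $\mathbb B$
of balls of radius $1/(10\sqrt{m_+})$. By orthogonality, a sequence of masses has at most
one $b$-tuple of modes in $\mathbb B$. We may therefore fix $\mathbb B$ and consider only
this tuple.

The conclusion is then an event built from Borel conditions by existential quantifiers
over Polish spaces, followed by countable set operations. So it is measurable for the
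completed law. By Fubini's theorem we may fix the masses outside $\Lambda$. We work in the
space of the coordinates $(1/m_x)_{x\in\Lambda}$, where the law is absolutely continuous.

Let $\mathcal G_M$ be the set of those $m$ which have the almost sure properties of
sect.~3, have a tuple in $\mathbb B$, and satisfy for this tuple both
Theorem~\ref{pthm} with the constant $M$ and
\begin{equation}\label{unif}
\|(1-\chi_{2L})\pi_l\|\le e^{-L^\gamma}\qquad\text{for }L\ge M,\ l\in S .
\end{equation}
It suffices to prove the conclusion at almost every point of each $\mathcal G_M$.

Let $\eps=2^{-i}<1/M$, and tile the space by cubes of side $\eps$. In each cube that meets
$\mathcal G_M$, choose one point $m\in\mathcal G_M$ and apply Theorem~\ref{pthm} to it.
Every point of the cube has the form $m^\xi$. Call such a point {\it exceptional} if
\[
\meas\{a\in[1,2A]^b:\ (\xi,a)\notin\cO\}>\sqrt\eps .
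\]
By Markov's inequality, exceptional points fill at most a fraction $\sqrt\eps$ of each
cube. By the Borel--Cantelli lemma, every $m'\in\mathcal G_M$ outside a null set is
exceptional for only finitely many $i$.

Fix such an $m'$ and a large $i$, and let $m$ be the point chosen in its cube. We have
found the required tori for the masses $m'$, but close to the linear tori of $m$. It
remains to compare the two tuples. Use primes for objects attached to $m'$. For $l\in S$,
put $\psi=\sqrt m\,\phi_l$ and $\psi'=\sqrt{m'}\,\phi_l'$. We have
$\|\mathcal L-\mathcal L'\|\le C\eps$, and $\langle\psi,\psi'\rangle\ge1/2$ by the choice
of $\mathbb B$. Hence
\[
|\mu_l-\mu_l'|\le C\eps,\qquad\|(\mathcal L'-(\mu_l')^2)\psi\|\le C\eps .
\]

Expand $\psi$ in the eigenvectors of $\mathcal L'$, and let $L=|\log\eps|^{2/\gamma}$.
By \eqref{unif} for $m$ and Corollary~\ref{loccor}(c) for $m'$, the part with
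$j\notin\cA'(L)$ has norm at most $2\eps$. For $j\in\cA'(L)\setminus\{l\}$,
Corollary~\ref{harcor} gives $|\mu_j'-\mu_l'|\ge L^{-C}$. Therefore
$\|\psi-\psi'\|\le\eps|\log\eps|^C$. So replacing the modes of $m$ by those of $m'$
changes $\eps u^{(0)}$ by $O(\eps^{7/4})$ in Lipschitz norm. This proves the theorem for
dyadic $\eps$ and amplitudes in $[1,2A]^b$, with the bound $C\eps^{7/4}$ in (2).

For general $\eps$, choose a dyadic $\eps'$ with $\eps'\le\eps<2\eps'$, and use the
amplitudes $(\eps/\eps')a\in[1,2A]^b$.
\end{proof}

\end{document}
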